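\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\TV}[1]{\lVert #1\rVert_{\mathrm{TV}}}
\newcommand{\e}{\varepsilon}
\newcommand{\sd}{\mathsf d}
\newcommand{\sn}{\mathsf n}
\newcommand{\sm}{\mathsf m}
\newcommand{\sj}{\mathsf j}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}

\begin{document}

\title{Universal mixing times for driven lattice gases at the triple point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study driven lattice gases on a segment of length $N$ between two reservoirs. The jump rates may be arbitrary local functions of the configuration, subject to irreducibility, invariance of the Bernoulli measures, and a concave flux with a non-degenerate maximum. We prove that the mixing time at the triple point is of order $N^{3/2}$, with no logarithmic correction and no cutoff. This order was previously known for the simple exclusion process, through exact formulas and monotone couplings. Our proof uses neither, and establishes an open boundary form of a conjecture of Jara for this class. It is based on a relative entropy in which the contribution of each site is weighted by the exponential of the height function. The drift acts on this functional through a positive definite quadratic form, which depends on the rates only through the curvature of the flux.
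\end{abstract}

\maketitle

\section{Introduction}

A driven lattice gas is a system of particles which jump with a bias, obey the exclusion rule, and have jump rates that depend on the nearby configuration. In one dimension, such a system is predicted to relax on the length scale $N$ in a time of order $N^{3/2}$, provided that the stationary flux is a curved function of the density \cite{BKSp}. The details of the rates should play no role. The number $3/2$ is the dynamical exponent of the Kardar--Parisi--Zhang (KPZ) universality class.

When the gas is placed between two reservoirs, the boundary densities select a low density, a high density or a maximal current phase \cite{K,PS}. These phases meet at the triple point, where both reservoirs have the density which maximizes the flux. There, a mixing time of order $N^{3/2}$ was proved by Schmid \cite{S} for the totally asymmetric simple exclusion process (TASEP), and by Ferrari and Schmid \cite{FS} for the asymmetric simple exclusion process (ASEP). Both proofs rely on exact formulas and on attractiveness, that is, on a coupling which preserves the order of configurations. Arbitrarily small changes of the rates destroy these properties. In this article, we show that the order of the mixing time persists without them.

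\subsection{Model and results}

Fix $r\geq 2$. For $\sigma\in\{0,1\}^r$, let $|\sigma|$ be its number of particles. Let $\mathsf c(\sigma,\sigma')\geq 0$ be rates which vanish unless $|\sigma|=|\sigma'|$ and $\sigma\neq\sigma'$. We set
\[
L_0f(\sigma)=\sum_{\sigma'}\mathsf c(\sigma,\sigma')\big(f(\sigma')-f(\sigma)\big),\qquad
L^s_0f(\sigma)=\frac1{r-1}\sum_{i=1}^{r-1}\big(f(\sigma^{i,i+1})-f(\sigma)\big),
\]
where $\sigma^{i,i+1}$ is obtained by exchanging the coordinates $i$ and $i+1$. We write $L_y$ and $L_y^s$ for the same operators acting on the block $\{y+1,\dots,y+r\}$. Let $\nu_p$ denote the Bernoulli-$p$-product measure, on any set of sites. The \textbf{flux} is the polynomial
\[
j(p):=\nu_p(\sj),\qquad\text{where}\quad \sj:=L_0\Big(\sum_{i=1}^r i\sigma_i\Big).
\]
We make three assumptions.
\begin{itemize}
\item[(A1)] Any $\sigma,\sigma'$ with $|\sigma|=|\sigma'|$ are connected by a sequence of moves, each of which has a positive rate in at least one direction.
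\item[(A2)] There is a function $g$ on $\{0,1\}^{r-1}$ such that for all $\sigma$,
\[
\sum_{\sigma'}\big(\mathsf c(\sigma',\sigma)-\mathsf c(\sigma,\sigma')\big)=g(\sigma_2,\dots,\sigma_r)-g(\sigma_1,\dots,\sigma_{r-1}).
\]
\item[(A3)] The flux is concave on $[0,1]$, and $j'(\rho)=0>j''(\rho)$ for some $\rho\in(0,1)$.
\end{itemize}
Assumption (A2) is the divergence condition of \cite{QV2}. It expresses that the Bernoulli measures are invariant on $\mathbb Z$. Taking $r$ large, (A1) and (A2) cover every translation invariant exclusion process with local rates and invariant Bernoulli measures in which nearest neighbor jumps to the right always have a positive rate. Several particles may also move at once. An example is the Katz--Lebowitz--Spohn type model \cite{KLS,PS} in which a particle jumps from $x$ to a vacant site $x+1$ at rate
\[
1+\beta\big(1-\eta(x-1)-\eta(x+2)\big),\qquad 0<|\beta|\leq \tfrac13 .
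\]
It is not attractive, and its flux is $p(1-p)(1+\beta(1-2p))$.

The \textbf{open lattice gas at the triple point} is the Markov chain $(\eta_t)_{t\geq0}$ on $\Omega_N=\{0,1\}^N$ with generator
\begin{equation}\label{eq:gen}
\mathcal Lf(\eta)=\sum_{y=1-r}^{N-1}\mathbf E\big[(L_y+\Gamma L_y^s)f(\eta)\big].
\end{equation}
Here $\mathbf E$ averages over independent Bernoulli-$\rho$ variables placed outside of $\{1,\dots,N\}$. The main case is $\Gamma=0$. In order to include weak asymmetry, we allow any $\Gamma=\Gamma_N\in[0,\Gamma_0\sqrt N]$, for a constant $\Gamma_0$. The chain is irreducible with stationary distribution $\pi:=\nu_\rho$. Writing $(P_t)_{t\geq 0}$ for its semigroup, the \textbf{$\e$-mixing time} is
\[
t^N_{\mathrm{mix}}(\e):=\inf\Big\{t\geq0\colon \max_{\eta\in\Omega_N}\TV{P_t(\eta,\cdot)-\pi}<\e\Big\}.
\]

\begin{theorem}\label{thm:main}
Assume \textup{(A1)--(A3)}. Then for every fixed $\e\in(0,1)$,
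\[
t^N_{\mathrm{mix}}(\e)\asymp N^{3/2}.
\]
Moreover, $\limsup_{N\to\infty}N^{-3/2}t^N_{\mathrm{mix}}(\e)\to0$ as $\e\to1$. In particular, there is no cutoff.
\end{theorem}

Jara conjectured that every conservative system with nice local interactions and a flux of non-vanishing curvature mixes in time $N^{3/2}$, up to logarithms; see Conjecture~1.5 in \cite{S}. The conjecture is formulated on the ring, and \cite{S} invokes it for the universality of the bound at the triple point. Theorem~\ref{thm:main} proves this universality under (A1)--(A3), without logarithms. We are not aware of an earlier result on the order of the mixing time for a driven lattice gas which is not attractive.

The TASEP rates with $\Gamma=q/(1-q)$ give, after a time change, the open ASEP with bias parameter $q$ and boundary rates $\frac12$ and $\frac q2$. For these boundary rates, we recover Theorem~1.1 of \cite{FS}, and we remove the logarithms from Theorem~1.2 of \cite{FS}, as conjectured there.

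Our second result describes the relaxation before the mixing time.

\begin{theorem}\label{thm:density}
Assume \textup{(A1)--(A3)}. For every $\e\in(0,1)$, there is a constant $C$ such that for all $N$ large enough, all $t>0$ and all $\eta\in\Omega_N$,
\[
\sum_{\eta'\in\Omega_N}\Big(P_t(\eta,\eta')-e^{C(1+N^3/t^2)}\pi(\eta')\Big)^+\leq\e .
\]
\end{theorem}

The exponent $N^3/t^2$ is the order of the relative entropy of a rarefaction fan of slope $1/t$ across the segment. Along the way, we also show that the stationary current at time $N^{3/2}$ has a variance of order at most $N$; see Proposition~\ref{pro:var}. Our results do not cover the ring, other reservoir densities (including the window of width $N^{-1/2}$ allowed in \cite{FS}), or invariant measures which are not of product form.

\subsection{Related work}

For the ASEP on a closed segment, Labb\'e and Lacoin \cite{LL} proved cutoff at a linear time. The study of mixing times with open boundaries was initiated by Gantert, Nestoridi and Schmid \cite{GNS}, who obtained the order $N$ in the high and low density phases. For the TASEP, last passage percolation gives cutoff in these phases \cite{ES}, and the order $N^{3/2}$ in the maximal current phase and on the ring \cite{S,SS}. The closest work to ours is \cite{FS}. It combines an exact formula for the stationary current with moderate deviations for second class particles and multi-species couplings. A spectral gap of order $N^{-3/2}$ was derived by the Bethe ansatz in \cite{GE,GS}, and the scaling limit of the periodic ASEP was recently constructed in \cite{ACS}.

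Results beyond solvable models mostly concern the stationary process on $\mathbb Z$. The coupling method of Bal\'azs and Sepp\"al\"ainen \cite{BS} yields the KPZ exponents for attractive systems with a microscopic concavity property \cite{BKS}. Quastel and Valk\'o \cite{QV1} transferred the $t^{1/3}$ law for the diffusivity to finite range exclusion processes. For lattice gases with the divergence condition, they proved in \cite{QV2} a lower bound $t^{1/4}$ and an upper bound $t^{1/2}$ in the sense of Laplace transforms, extending \cite{LQSY}. These methods do not address worst case initial conditions.

Our argument draws on several known ideas. Relative entropy methods for particle systems go back to Yau \cite{Y}. The site by site decomposition of the entropy is as in Lu and Yau \cite{LY}, and a local entropy balance for the TASEP appears in the work of Jensen and Varadhan; see \cite{V}. For the deterministic Burgers equation, testing the entropy inequality against a function of the height produces a quartic term with a sign. This form of the div-curl argument is used by De Lellis, Otto and Westdickenberg \cite{DOW}; see also \cite{GJO}. Modifying an entropy so that it detects the antisymmetric part of a generator is the principle of hypocoercivity \cite{Vi}. Finally, the way we trade a tilt of the current for a change of the boundary density is reminiscent of the identity of Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS}. What is new here is a microscopic inequality which remains effective down to the scale of the equilibrium fluctuations.

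\subsection{Overview of the proof}

We reveal the configuration from left to right. Conditionally on the sites up to $y$, let $\rho+u_y$ be the probability that the next site is occupied, and let $v_y$ be the covariance of the next two sites. By the chain rule, the relative entropy with respect to $\pi$ is comparable to $\sum_y\E[u_y^2]$. Estimating its decay by the Dirichlet form ignores the drift, and cannot give a time scale below $N^2$.

We therefore multiply the $y$th term by $e^{-\theta h(y)}$, where $h$ is the centered height function and $\theta$ is a small multiple of $N^{-1/2}$. To leading order, the drift then contributes
\begin{equation}\label{eq:heur}
-\frac{\theta\,|j''(\rho)|}{12\rho(1-\rho)}\sum_y\E\Big[e^{-\theta h(y)}\big(u_y^4+3u_y^2v_y+3v_y^2\big)\Big]
\end{equation}
to the time derivative. The term $u^4$ is predicted by the Burgers equation. The other two terms come from fluctuations, and they complete $u^4$ to a positive definite form in $(u^2,v)$. The weighted entropy $\varphi$ thus behaves like a solution of $\dot\varphi\leq-c\theta\varphi^2/N$, which relaxes on the time scale $N/\theta\asymp N^{3/2}$.

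There are three difficulties. First, the derivative contains many terms which are much larger than \eqref{eq:heur}. We show that they telescope, by constructing an explicit corrector on the simplex of probability measures on one block. Second, the weights must be normalized. The normalization contributes at the order of \eqref{eq:heur}, but it turns out to preserve positivity. Third, the weights tilt the process by its current, and the tilt must be removed. While the entropy is large, the tilt has a bounded second moment, so a fixed fraction of the law improves, and we iterate on the remainder. Once the entropy is bounded, we prove a law of large numbers for the current on the time scale $N^{3/2}$, which makes the tilt negligible.

\subsection{Outline of the paper}

Section~\ref{sec:prelim} collects identities for the flux and estimates for measures on a block. Section~\ref{sec:local} contains the local entropy inequality, and Section~\ref{sec:global} turns it into a bound on the weighted entropy. In Section~\ref{sec:current}, we deduce estimates on the current. Theorem~\ref{thm:density} and the upper bound in Theorem~\ref{thm:main} are proved in Section~\ref{sec:upper}, and the lower bound in Section~\ref{sec:lower}.

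\subsection{Notation}

Positive constants $c,C$, and the constants in $O(\cdot)$, depend only on the rates and on $\Gamma_0$. They may change from line to line, and further dependencies are indicated by subscripts. We write $f\asymp f'$ if the ratio is bounded away from $0$ and $\infty$. The size $N$ is always large enough. We write $\mu(f)$ for the integral of $f$ with respect to $\mu$, and $H(\mu|\mu')$ for the relative entropy. For $p,q\in[0,1]$, $H(p|q)$ is the relative entropy of the two Bernoulli laws. A probability measure $\mu$ on $\Omega_N$ is \textbf{$\lambda$-warm} if $\mu\leq e^\lambda\pi$.

\section{Preliminaries}\label{sec:prelim}

\subsection{The flux}

We set $\chi(p)=p(1-p)$ and
\[
\chi=\chi(\rho),\qquad a=1-2\rho,\qquad b=-j''(\rho)>0,\qquad j_*=j(\rho).
\]
Let $\gamma(p)=\nu_p(g)$. After adding a constant to $g$, we may assume that $\gamma(\rho)=0$. On $\{0,1\}^r$, we write $g=g(\sigma_1,\dots,\sigma_{r-1})$ and $g^+=g(\sigma_2,\dots,\sigma_r)$. Call $\nu$ \textbf{exchangeable} if $\nu(\sigma)$ depends only on $|\sigma|$. For such $\nu$, (A2) gives
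\begin{equation}\label{eq:exch}
\nu(L_0f)=\nu\big((g^+-g)f\big).
\end{equation}
Summing over the blocks in \eqref{eq:gen}, the right side telescopes, so $\pi$ is invariant. As $\pi$ has full support, (A1) implies that the chain is irreducible. Taking $\nu=\nu_p$ and $f=\sum_i i(\sigma_i-p)$ in \eqref{eq:exch}, we get
\begin{equation}\label{eq:jgamma}
j(p)=\nu_p\Big(g\sum_{i<r}(\sigma_i-p)\Big)=\chi(p)\gamma'(p).
\end{equation}
We write $\xi_i=\sigma_i-\rho$ and $\xi_A=\prod_{i\in A}\xi_i$, as well as
\[
S_i=\sum_{k\leq i}\xi_k,\qquad Y_i=\sum_{k<l\leq i}\xi_k\xi_l .
\]
Since $\nu_p/\pi=\prod_i(1+(p-\rho)\xi_i/\chi)$, every function $f$ satisfies
\begin{equation}\label{eq:deriv}
\pi\Big(f\sum_{|A|=k}\xi_A\Big)=\frac{\chi^k}{k!}\,\frac{d^k}{dp^k}\nu_p(f)\Big|_{p=\rho}.
\end{equation}
The concavity of the flux enters through the following lemma.

\begin{lemma}\label{lem:G}
The function $G(p):=(p-\rho)\gamma(p)-j_*H(p|\rho)-j(p)H(\rho|p)$ extends continuously to $[0,1]$. It is strictly positive for $p\neq\rho$, and
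\[
G(p)=\frac b{12\chi}(p-\rho)^4+O(|p-\rho|^5).
\]
\end{lemma}

\begin{proof}
Continuity follows from $j(0)=j(1)=0$. The quantities $\gamma(p)$, $H(p|\rho)$ and $H(\rho|p)$ are the integrals from $\rho$ to $p$ of $j(q)$, $p-q$ and $q-\rho$ against $dq/\chi(q)$. Hence,
\[
G(p)=(p-\rho)\int_\rho^p\big(j(q)-l(q)\big)\frac{dq}{\chi(q)},
\]
where $l$ is the affine function which agrees with $j$ at $\rho$ and $p$. Since $j$ is a concave polynomial which is not affine, $j>l$ between these points. A Taylor expansion gives the last claim.
\end{proof}

\subsection{Exponential weights}

For a small parameter $\theta>0$, we define
\[
\omega(\sigma_i)=1+\theta\xi_i,\qquad \omega_i=\omega(\sigma_1)\cdots\omega(\sigma_i),\qquad W=\sum_{i=1}^{r-1}\omega_i,
\]
with $\omega_0=1$, and
\[
\vartheta=\log\frac{\omega(1)}{\omega(0)},\qquad \alpha=\frac\vartheta\theta=1-\frac{a\theta}2+O(\theta^2).
\]
Let $\rho^\pm$ be given by $\rho^\pm/(1-\rho^\pm)=e^{\pm\vartheta}\rho/(1-\rho)$. Then $\rho^\pm=\rho\pm\chi\theta+O(\theta^2)$. On a single site, $\nu_{\rho^+}=\omega\nu_\rho$, and $\nu_\rho$ is proportional to $\omega\nu_{\rho^-}$.

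\begin{lemma}\label{lem:W}
We have $L_0W=-\theta\sj+O(\theta^2)$, $\pi(L_0W)=-\gamma(\rho^+)$ and $\gamma(\rho^\pm)=\pm\vartheta j_*+O(\theta^3)$.
\end{lemma}

\begin{proof}
The first claim follows from $W=r-1+\theta\sum_i(r-i)\xi_i+O(\theta^2)$. By \eqref{eq:exch}, we have $\pi(L_0\omega_i)=\pi(g\omega_{i-1})-\pi(g\omega_i)$, and summing over $i$ gives the second claim. By \eqref{eq:jgamma}, the derivative of $\gamma$ with respect to $\log\frac p{1-p}$ is $j$. The third claim thus follows from $j'(\rho)=0$.
\end{proof}

\subsection{Measures on a block}

Let $\nu$ be a strictly positive probability measure on $\{0,1\}^r$. We attach to it the numbers
\[
p=\nu(\sigma_1),\qquad u=p-\rho,\qquad v_k=\mathrm{Cov}_\nu(\xi_1,\xi_2\cdots\xi_{k+1}),\qquad v=v_1,\qquad \Delta=\TV{\nu-\nu_p},
\]
and
\[
\sd=\max_{|\sigma|=|\sigma'|}|\nu(\sigma)-\nu(\sigma')|,\qquad
\sn^2=\sd^2+u^2v^2+v^4+\sum_{k=2}^{r-1}v_k^2,\qquad \sm^2=\sn^2+\Gamma^2\sd^2 .
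\]
One should think of $u^2$ and $v$ as the main quantities, and of $\sn$ and $\sm$ as errors. With $\psi(z)=z-1-\log z\geq(\sqrt z-1)^2$, the \textbf{entropy production} in the block is
\begin{equation}\label{eq:D}
D:=\sum_{\sigma,\sigma'}\mathsf c(\sigma,\sigma')\nu(\sigma)\,\psi\Big(\frac{\nu(\sigma')}{\nu(\sigma)}\Big)\geq c\,\sd^2,
\end{equation}
where the inequality follows from (A1).

\begin{lemma}\label{lem:block}
We have $\nu-\nu_p=v\chi^{-2}Y_r\pi+O(\sn)$. In particular,
\[
\Delta\leq C(|v|+\sn),\qquad |u|\Delta+\Delta^2\leq C\sn,\qquad (\nu-\nu_p)(\sj)=-\tfrac b2v+O(\sn).
\]
\end{lemma}

\begin{proof}
Let $M_k=\nu(\xi_1\cdots\xi_k)$. Then $\nu(\xi_A)=M_{|A|}+O(\sd)$, and so $M_{k+1}=uM_k+v_k+O(\sd)$. This gives $M_2=u^2+v+O(\sd)$, and by induction $M_k=u^k+O(\sn)$ for $k\geq3$. Hence, both sides of the first claim integrate each $\xi_A$ to $v\mathbf 1_{|A|=2}+O(\sn)$. The other claims follow, using \eqref{eq:deriv} for the last one.
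\end{proof}

Let $\nu^\flat$ be the law of $(\sigma_1,\dots,\sigma_{r-1})$, and let $\nu^{\sigma_1}$ be the conditional law of $(\sigma_2,\dots,\sigma_r)$ given $\sigma_1$. A \textbf{corrector} is a function $U$ on the strictly positive probability measures on $\{0,1\}^{r-1}$. We set
\[
\nabla U(\nu):=\nu\big(\omega(\sigma_1)U(\nu^{\sigma_1})\big)-U(\nu^\flat).
\]
Such expressions will telescope along the segment. Our first corrector controls $\sn$.

\begin{lemma}\label{lem:V}
Let $V(\nu')=\nu'(\xi_1)^4+\sum_{k=2}^{r-1}\nu'(\xi_1\cdots\xi_k)^2$. For small $\theta$,
\[
\nabla V\geq c\,\sn^2-C\sd(\sd+u^2+|v|)-C\theta(u^4+v^2).
\]
\end{lemma}

\begin{proof}
For $k<r$, the random variable $\nu(\xi_2\cdots\xi_{k+1}\,|\,\sigma_1)$ has mean $M_k+O(\sd)$. Its covariance with $\xi_1$ is $v_k$, so its variance is at least $v_k^2$. For $k=1$, we combine this with
\[
y^4-x^4\geq4x^3(y-x)+c\,x^2(y-x)^2+c(y-x)^4 .
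\]
For $k\geq2$, we use that $|M_k|\leq C(u^2+|v|+\sn)$. Together, this gives
\[
\nu\big(V(\nu^{\sigma_1})\big)-V(\nu^\flat)\geq c(\sn^2-\sd^2)-C\sd(u^2+|v|+\sn).
\]
We conclude by Young's inequality, since $\omega\geq1-\theta$, $V\geq0$ and $V(\nu^\flat)\leq C(u^4+v^2+\sn^2)$.
\end{proof}

\section{A local entropy inequality}\label{sec:local}

All statements in this section concern a single block. For a strictly positive probability measure $\nu$ on $\{0,1\}^n$ and $q\in(0,1)$, let $F_i^q$ be the density of the law of $(\sigma_1,\dots,\sigma_i)$ with respect to $\nu_q$, where $F^q_0=1$. We define the weighted log-likelihood and its linearization by
\[
\Xi^q_\nu=\sum_{i=1}^n\omega_{i-1}\log\frac{F_i^q}{F_{i-1}^q},\qquad
\Lambda^q_\nu=\sum_{i=1}^n\omega_{i-1}\big(F_i^q-F_{i-1}^q\big).
\]
For $n=r$, we set
\[
\cB=\nu(L_0\Xi_\nu^\rho)+\vartheta j_*H(p|\rho),\qquad \cB^s=\nu(L_0^s\Xi^\rho_\nu),
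\]
as well as
\[
\cK=G(p)+\frac b{4\chi}(u^2v+v^2),\qquad \cK_\e=\cK-\e(u^4+v^2)+\e^{-1}\sm^2 .
\]
We will see that $\cB+\Gamma\cB^s$ bounds the contribution of one block to the derivative of the weighted entropy.

\begin{proposition}\label{pro:local}
For every $\e\in(0,1)$, there is $\theta_\e>0$ with the following property. If $(1+\Gamma)\theta\leq\theta_\e$, then there is a corrector $\hat U$ with $\hat U(\pi)=0$ and $|\hat U(\nu_{\rho^-})-\alpha\vartheta j_*|\leq C_\e\theta^3$ such that for all strictly positive $\nu$,
\[
\cB+\Gamma\cB^s+\nabla\hat U\leq-\theta\cK_\e+C_\e\theta^5 .
\]
\end{proposition}

We first construct the main part of the corrector. We then treat measures close to $\pi$ by a Taylor expansion, and all other measures by a continuity argument.

\subsection{Construction of the corrector}

Define $\Pi$ on $(0,1)$ by $\Pi(\rho)=0$ and
\begin{equation}\label{eq:Pi}
\Pi'(q)=\frac1{\chi(q)}\,\nu_q\Big(g\sum_{i<r}\omega_{i-1}(\sigma_i-q)\Big)=\gamma'(q)+\theta k(q)+O(\theta^2),
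\end{equation}
where $k(q)=\chi(q)^{-1}\nu_q(g\sum_{i<r}S_{i-1}(\sigma_i-q))$. For a measure $\nu'$ on $\{0,1\}^{r-1}$, let
\[
U(q,\nu')=-\nu_q(g\Lambda^q_{\nu'})-\Pi(q).
\]
This is smooth in $(\theta,q)$ and affine in $\nu'$. At $\theta=0$, it equals $-\nu'(g)$ for every $q$. The function $(q,q')\mapsto\nu_q(g\Lambda^q_{\nu_{q'}})$ vanishes on the diagonal, where its $q'$-derivative is $\Pi'(q)$. Its $q$-derivative there is thus $-\Pi'(q)$, and so
\begin{equation}\label{eq:stat}
\partial_qU(q,\nu')=0\qquad\text{at }\nu'=\nu_q .
\end{equation}
We define the corrector $U(\nu'):=U(q,\nu')$, where $q$ is the point of $[\frac\rho2,\frac{1+\rho}2]$ closest to $\nu'(\sigma_1)$.

The following identity allows us to change the reference density from $\rho$ to $p$:
\begin{equation}\label{eq:change}
\Xi_\nu^\rho=\Xi_\nu^p-H(\rho|p)W+\big(\text{a function of }|\sigma|\big).
\end{equation}
Indeed, on a single site, $\log(\nu_p/\nu_\rho)+H(\rho|p)$ is a multiple of $\xi_i$. Moreover, $\theta\sum_{i\leq r}\omega_{i-1}\xi_i=\omega_r-1$ depends only on $|\sigma|$.

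\subsection{Expansion near equilibrium}

Fix a small neighborhood $\mathcal U$ of $\pi$. For $\nu\in\mathcal U$, let $p^{\sigma_1}=\nu(\sigma_2\,|\,\sigma_1)$. We claim that
\begin{equation}\label{eq:decomp}
\cB+\nabla U=\mathcal M-H(\rho|p)(\nu-\nu_p)(L_0W)+\mathcal Q+\mathcal R,
\end{equation}
where
\begin{align*}
\mathcal M&=\vartheta j_*H(p|\rho)-H(\rho|p)\nu_p(L_0W)-\theta u\Pi(p),\\
\mathcal Q&=\nu(L_0\Xi^p_\nu)-\nu_p(L_0\Lambda^p_\nu),\\
\mathcal R&=\nu\Big(\omega(\sigma_1)\big[U(p^{\sigma_1},\nu^{\sigma_1})-U(p,\nu^{\sigma_1})\big]\Big).
\end{align*}
To see this, note that $F_1^p=1$, and hence $\omega(\sigma_1)\Lambda^p_{\nu^{\sigma_1}}(\sigma_2,\dots,\sigma_r)=\Lambda_\nu^p(\sigma)$. Further, $\nu_p(g\Lambda^p_{\nu^\flat})=\nu_p(g\Lambda^p_\nu)$, as $(F_i^p)$ is a martingale under $\nu_p$. Since $\nu(\omega(\sigma_1))=1+\theta u$, we get from \eqref{eq:exch} that
\[
\nabla U-\mathcal R=-\nu_p\big((g^+-g)\Lambda_\nu^p\big)-\theta u\Pi(p)=-\nu_p(L_0\Lambda^p_\nu)-\theta u\Pi(p).
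\]
Together with \eqref{eq:change}, this proves \eqref{eq:decomp}.

The next lemma is the central computation. It identifies the coefficient of $v^2$.

\begin{lemma}\label{lem:coef}
Let $\nu=(1+sY_r)\pi$, so that $p=\rho$ and $v=s\chi^2$. As $s\to0$,
\[
\partial_\theta(\mathcal Q+\mathcal R)\big|_{\theta=0}=-\frac b{4\chi}v^2+O(|s|^3).
\]
\end{lemma}

\begin{proof}
Let $n=r-1$, $S=S_n$ and $Y=Y_n$, and let $Y^{(3)}$ be the third elementary symmetric polynomial in $\xi_1,\dots,\xi_n$. Unspecified sums run over $1\leq i\leq n$. From $\xi_i^2=\chi+a\xi_i$, we get
\begin{equation}\label{eq:alg}
\begin{aligned}
S^2&=2Y+aS+n\chi, &\quad \sum\xi_iS_{i-1}^2&=2Y^{(3)}+aY+\chi\sum(i-1)\xi_i,\\
YS&=3Y^{(3)}+2aY+(n-1)\chi S, &\quad \sum\xi_i(S-S_i)^2&=2Y^{(3)}+aY+\chi\sum(n-i)\xi_i .
\end{aligned}
\end{equation}

We start with $\mathcal Q$. The measure $\nu$ is exchangeable with $F_i^\rho=1+sY_i$, and $\partial_\theta\omega_i=S_i$ at $\theta=0$. By \eqref{eq:exch} and an expansion of the logarithm, $\partial_\theta\mathcal Q=s^2\pi((g^+-g)R_r)+O(|s|^3)$, where
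\[
R_m:=\sum_{i\leq m}S_{i-1}(Y_i-Y_{i-1})\Big(Y_m-\frac{Y_i+Y_{i-1}}2\Big)=\frac12\sum_{i\leq m}\xi_i(Y_m-Y_i)^2 .
\]
The second equality is a summation by parts. Averaging $R_r$ over its last variable gives $R_n+\frac\chi2S^3$. Averaging it over its first variable, and relabeling the others, gives
\[
R_n+\frac\chi2\Big(2YS+aS^2+\sum\xi_i(S-S_i)^2\Big).
\]
Since $S^3=2YS+aS^2+n\chi S$, we obtain
\begin{equation}\label{eq:Q1}
\partial_\theta\mathcal Q=\frac{s^2\chi}2\,\pi\Big(g\Big[\sum\xi_i(S-S_i)^2-n\chi S\Big]\Big)+O(|s|^3).
\end{equation}

For $\mathcal R$, let $U_1=\partial_\theta U|_{\theta=0}$. As $U$ does not depend on $q$ at $\theta=0$, the derivative $\partial_\theta\mathcal R$ is the mean of $U_1(p^{\sigma_1},\nu^{\sigma_1})-U_1(\rho,\nu^{\sigma_1})$. With $\xi=\sigma_1-\rho$, we have
\[
\nu^{\sigma_1}=(1+sY+s\xi S)\pi,\qquad p^{\sigma_1}=\rho+s\chi\xi .
\]
By \eqref{eq:stat}, $\partial_qU_1(q,\nu')=(\nu'-\nu_q)(\phi_q)$ for some function $\phi_q$ which is smooth in $q$. Integrating in $q$, the above difference equals
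\[
s\chi\xi\;\pi\big(\phi_\rho\,(sY+\tfrac12s\xi S)\big)+O(|s|^3),
\]
which has mean $\frac12s^2\chi^2\pi(\phi_\rho S)+O(|s|^3)$. By \eqref{eq:deriv}, $\pi(\phi_\rho S)=\chi\,\partial_q\partial_{q'}U_1(q,\nu_{q'})$ at $q=q'=\rho$. For the measure $\nu_{q'}$, we have $F_i^q=\prod_{l\leq i}(1+(q'-q)(\sigma_l-q)/\chi(q))$. Therefore,
\[
U_1(q,\nu_{q'})=-\int_\rho^qk-(q'-q)k(q)-(q'-q)^2k_2(q)+O(|q'-q|^3),
\]
with $\chi^2k_2(\rho)=\pi(g\sum\xi_iS_{i-1}^2)$, and the mixed derivative is $2k_2(\rho)-k'(\rho)$. Differentiating the definition of $k$ gives $\chi^2k'(\rho)=\pi(g[YS-\chi\sum S_{i-1}-aY])$. Hence,
\begin{equation}\label{eq:R1}
\partial_\theta\mathcal R=\frac{s^2\chi}2\,\pi\Big(g\Big[2\sum\xi_iS_{i-1}^2-YS+\chi\sum(n-i)\xi_i+aY\Big]\Big)+O(|s|^3).
\end{equation}

By \eqref{eq:alg}, the brackets in \eqref{eq:Q1} and \eqref{eq:R1} add up to $3Y^{(3)}+2aY-\chi S$. Finally, \eqref{eq:deriv} and \eqref{eq:jgamma} yield
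\[
\pi\big(g[3Y^{(3)}+2aY-\chi S]\big)=\frac{\chi^2}2\big(\chi\gamma'''+2a\gamma''-2\gamma'\big)(\rho)=\frac{\chi^2}2j''(\rho).
\]
The sum of the main terms is thus $-\frac14s^2\chi^3b=-bv^2/(4\chi)$.
\end{proof}

\begin{lemma}\label{lem:near}
For $\nu\in\mathcal U$ and small $\theta$,
\[
\cB+\nabla U=-D-\theta\cK+O\Big(\theta\sn(u^2+|v|+\sn)+\theta^2(v^2+|u|^3)+\theta^3u^2\Big).
\]
\end{lemma}

\begin{proof}
We estimate the terms in \eqref{eq:decomp}, all of which are smooth in $(\theta,\nu)$ up to $\theta=0$.

By Lemma~\ref{lem:W} and \eqref{eq:Pi}, the function $\mathcal M+\theta G(p)$ and its $\theta$-derivative vanish at $\theta=0$. Its expansion in $u$ starts at order $u^2$. Since $\theta\chi\Pi'(\rho)=\pi(g\omega_{r-1})=\gamma(\rho^+)$, the coefficient of $u^2$ is $(\vartheta j_*-\gamma(\rho^+))/(2\chi)=O(\theta^3)$. Thus,
\[
\mathcal M=-\theta G(p)+O(\theta^2|u|^3+\theta^3u^2).
\]
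Next, $H(\rho|p)=u^2/(2\chi)+O(|u|^3)$, so Lemmas~\ref{lem:W} and~\ref{lem:block} give
\[
-H(\rho|p)(\nu-\nu_p)(L_0W)=-\frac{\theta b}{4\chi}u^2v+O(\theta u^2\sn+\theta^2u^2|v|).
\]

At $\theta=0$, we have $\mathcal R=0$ and $\mathcal Q=\nu(L_0\log F_r^p)-\nu_p(L_0F_r^p)=-D$. Hence, $\mathcal T=(\mathcal Q+\mathcal R+D)/\theta$ is smooth. For every $\theta$, each of $\mathcal Q$, $\mathcal R$ and $D$ is $O(\Delta^2)$. For $\mathcal Q$, this holds because $\Lambda^p_\nu=O(\Delta)$ and $\Xi^p_\nu=\Lambda^p_\nu+O(\Delta^2)$. For $\mathcal R$, it follows from $p^{\sigma_1}-p=O(\Delta)$ and \eqref{eq:stat}. Taylor's theorem in the coordinates $(\theta,u,\nu-\nu_p)$ now provides a fixed quadratic form $\mathsf q$ with
\[
\mathcal T=\mathsf q(\nu-\nu_p)+O\big(\Delta^2(\theta+|u|+\Delta)\big).
\]
Lemma~\ref{lem:coef} states that $\mathsf q(\chi^{-2}Y_r\pi)=-b/(4\chi)$. By Lemma~\ref{lem:block}, we obtain $\mathcal T=-\frac b{4\chi}v^2+O(|v|\sn+\sn^2+\theta v^2)$, which finishes the proof.
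\end{proof}

\subsection{Estimates away from equilibrium}

Write $\Xi^\rho_\nu=\log F_r^\rho+\theta\Theta$. All conditional probabilities occurring in $\Theta(\sigma)$ are at least $\nu(\sigma)$, and so
\begin{equation}\label{eq:Theta}
|\Theta(\sigma)|\leq C(1+|\log\nu(\sigma)|).
\end{equation}

\begin{lemma}\label{lem:far}
For every $\e>0$, all $\theta$ small enough in terms of $\e$, and all strictly positive $\nu$,
\[
\cB+\nabla U\leq-\tfrac12D-\theta\cK+\e\theta(u^4+v^2)+C_\e\theta\sn^2+C_\e\theta^5 .
\]
\end{lemma}

\begin{proof}
For $\nu\in\mathcal U$, this follows from Lemma~\ref{lem:near} and Young's inequality. Let $\nu\notin\mathcal U$. We write $o(1)$ for bounded quantities which tend to $0$, uniformly in $\nu$, as $\theta+\Delta\to0$.

By (A2), $\nu(L_0\log F_r^\rho)=-D+\nu(g^+-g)$. The corrector $\tilde U(\nu')=(U(\nu')+\nu'(g))/\theta$ is bounded and Lipschitz, uniformly in $\theta$. Since $\nu(\TV{\nu^{\sigma_1}-\nu_p})=\Delta$, we get $\nabla\tilde U=O(\theta+\Delta)$. Moreover, $\nu(\xi_1g^+)=u\gamma(p)+O(\Delta)$. Hence,
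\[
\cB+\nabla U=-D+\theta\big[\nu(L_0\Theta)+j_*H(p|\rho)-u\gamma(p)+o(1)\big].
\]
We claim that
\begin{equation}\label{eq:soft}
\nu(L_0\Theta)\leq CD+j(p)H(\rho|p)+o(1).
\end{equation}
Constant configurations do not move, and $|\log\nu(\sigma')|\leq|\log\nu(\sigma)|+1+\psi(\nu(\sigma')/\nu(\sigma))$. By \eqref{eq:Theta},
\[
\nu(L_0\Theta)\leq CD+C\sum_{0<|\sigma|<r}\nu(\sigma)(1+|\log\nu(\sigma)|).
\]
The sum is bounded, and tends to $0$ as $\Delta+\min(p,1-p)\to0$. As $j\geq0$, it remains to consider $\theta+\Delta\to0$ with $p$ in a compact subset of $(0,1)$. There, $\nu(L_0\Theta)$ is uniformly continuous in $(\theta,\nu)$. Its value at $(0,\nu_p)$ is $j(p)H(\rho|p)$ by \eqref{eq:change} and Lemma~\ref{lem:W}. This proves \eqref{eq:soft}.

Since $|v|\leq C\Delta$, we arrive at $\cB+\nabla U\leq-\frac12D-\theta\cK+\theta\,o(1)$ for small $\theta$. Suppose that $\sn$ is below a small threshold depending on $\e$. Then $\Delta\leq C\sqrt\sn$ is small, so $\nu\notin\mathcal U$ forces $|u|\geq c$, and the term $o(1)$ is at most $\e u^4$. Otherwise, it is at most $C_\e\sn^2$.
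\end{proof}

The next lemma is only needed when $\Gamma>0$.

\begin{lemma}\label{lem:stir}
For small $\theta$, we have $\cB^s\leq-c\,\sd^2+C\theta^2(u^4+v^2+\sn^2)$.
\end{lemma}

\begin{proof}
Let $D^s\geq c\,\sd^2$ be defined as in \eqref{eq:D}, with the rates of $L_0^s$. These rates are symmetric. Hence $\cB^s=-D^s+\theta\nu(L_0^s\Theta)$, and
\[
D^s\asymp\sum\big(\nu(\sigma)-\nu(\sigma')\big)\log\frac{\nu(\sigma)}{\nu(\sigma')},\qquad
|\nu(L_0^s\Theta)|\leq\sum|\nu(\sigma)-\nu(\sigma')|\,|\Theta(\sigma)-\Theta(\sigma')|,
\]
where we sum over pairs which differ by an adjacent transposition. On $\mathcal U$, \eqref{eq:change} shows that $|\Theta(\sigma)-\Theta(\sigma')|\leq C(u^2+\Delta)$. Outside of $\mathcal U$, we have $u^2+\Delta\geq c$, and we use \eqref{eq:Theta}. For $0<y\leq x\leq1$ and $d=(x-y)\log\frac xy$, we have $x-y\leq\sqrt{xd}$, and so $(x-y)(1+|\log y|)\leq C\sqrt d+d$. In both cases,
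\[
|\nu(L^s_0\Theta)|\leq C(u^2+\Delta)\sqrt{D^s}+CD^s .
\]
We conclude by Young's inequality and Lemma~\ref{lem:block}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:local}]
Set $\hat U=U-A\theta V$, and combine Lemma~\ref{lem:far} for $\e/4$ with Lemmas~\ref{lem:stir} and~\ref{lem:V}. We choose $A=A(\e)$ so large that the total coefficient of $\theta\sn^2$ is at most $-\e^{-1}$. After Young's inequality for the term $CA\theta\sd(u^2+|v|)$, we obtain
\begin{align*}
\cB+\Gamma\cB^s+\nabla\hat U\leq{}&-\theta\cK-\e^{-1}\theta\sn^2+\theta\big(\tfrac\e2+C_\e(1+\Gamma)\theta\big)(u^4+v^2)\\
&-\big(c(1+\Gamma)-C_\e\theta\big)\sd^2+C_\e\theta^5 .
\end{align*}
This is the claimed inequality once $(1+\Gamma)\theta$ is small.

For $q$ close to $\rho$, we have $U(\nu_q)=-\Pi(q)$ and $V(\nu_q)=O(|q-\rho|^4)$. Hence $\hat U(\pi)=0$. By \eqref{eq:Pi} and Lemma~\ref{lem:W}, $\hat U(\nu_{\rho^-})=\vartheta j_*+\theta^2\chi k(\rho)$ up to an error of at most $C_\e\theta^3$. Finally, \eqref{eq:deriv}, \eqref{eq:jgamma} and $j'(\rho)=0$ give $\chi k(\rho)=\frac12\chi^2\gamma''(\rho)=-\frac12aj_*$, which matches the expansion of $\alpha\vartheta j_*$.
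\end{proof}

\section{Decay of the weighted entropy}\label{sec:global}

\subsection{The tilted process}

The \textbf{current} $J_t$ is the net number of particles which have entered from the left reservoir until time $t$. Its mean under $\pi$ is $j_*t$, and we set $\bar J_t=J_t-j_*t$. For a given initial law, let
\[
m_t(\eta)=\E\big[e^{-\vartheta\bar J_t}\mathbf 1_{\eta_t=\eta}\big].
\]
This measure is strictly positive for $t>0$. We extend it to a measure $\hat m_t$ by adding independent Bernoulli-$\rho^-$ variables on the sites $1-r,\dots,0$, and Bernoulli-$\rho$ variables on the sites $x>N$. For $y\geq-r$, define the \textbf{weight}
\[
w_y=\nu_{\rho^-}(\omega)^{-r}\prod_{x=1-r}^y\omega(\eta(x)).
\]
Under $w_0\hat m_t$, all added variables are Bernoulli-$\rho$. Moreover, a move which increases $J_t$ by $k$ multiplies $w_0$ by $e^{-\vartheta k}$. Hence, for every function $f$ on $\Omega_N$,
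\begin{equation}\label{eq:forward}
\frac d{dt}m_t(f)=\hat m_t\big((\mathbb L+\vartheta j_*)(w_0f)\big),\qquad \mathbb L:=\sum_{y=-r}^{N-1}(L_y+\Gamma L_y^s).
\end{equation}

Let $\nu^{(y)}$ be the conditional law of $(\eta(y+1),\dots,\eta(y+r))$ given $(\eta(x))_{x\leq y}$ under $\hat m_t$. For a function $f$ of a measure on a block, we write $[f]_y=\hat m_t(w_yf(\nu^{(y)}))$. With $\cN=u^4+v^2+\sm^2$, we set
\[
Z_y=[1]_y,\qquad \bar Z=\frac1N\sum_{y=0}^{N-1}Z_y,\qquad \Phi=\sum_{y=0}^{N-1}[H(p|\rho)]_y,\qquad \varphi=\frac\Phi{\bar Z},\qquad X=\frac N{\bar Z}\sum_{y=-r}^{N-1}[\cN]_y .
\]
We call $\varphi$ the \textbf{weighted entropy}. All of these quantities depend on time. Note that $Z_0=\E[e^{-\vartheta\bar J_t}]$, that $Z_y=Z_0(1+O(\theta^2))$ for $y<0$, and that $Z_{y+1}-Z_y=\theta[u]_y$. Since $2u^2\leq H(p|\rho)\leq Cu^2$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
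\varphi\leq C\sqrt X\qquad\text{and}\qquad|Z_x-Z_{x'}|\leq\theta\Big(\Phi\sum_{y=0}^{n-1}Z_y\Big)^{1/2}\quad\text{for }0\leq x,x'\leq n\leq N.
\end{equation}
The following proposition is the main estimate of the paper.

\begin{proposition}\label{pro:main}
There is a constant $c_0>0$ such that the following holds. Let the initial law be $\lambda$-warm for some $\lambda\geq1$. Let $\theta,t>0$, and set
\[
\tau=\frac{\theta t}N,\qquad \delta=\theta\sqrt N+N^{-1/4},\qquad \cI_t=\frac\theta N\int_0^tX_s\,ds .
\]
If $\theta^2N(\lambda+\tau)\leq c_0$, then $\frac12\leq Z_y/\bar Z\leq2$ for all $-r\leq y\leq N$ up to time $t$, and
\begin{align}
\varphi_t+\cI_t&\leq C(\lambda+\tau),\label{eq:A}\\
\big|\log\E[e^{-\vartheta\bar J_t}]\big|+\big|\log\E[e^{-2\vartheta\bar J_t}]\big|&\leq C\big(1+\sqrt{\tau(\lambda+\tau)}\big),\label{eq:B}\\
c\,\cI_t&\leq\log\E[e^{-\vartheta\bar J_t}]+C(\lambda+\delta\tau).\label{eq:C}
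\end{align}
\end{proposition}

\subsection{Time derivatives}

We begin by summing the local inequality over the segment.

\begin{lemma}\label{lem:Phi}
Under the assumptions of Proposition~\ref{pro:local}, we have for $t>0$ that
\[
\frac d{dt}(\Phi-\alpha Z_0)\leq\sum_{y=-r}^{N-1}\big[-\theta\cK_\e+C_\e\theta^5\big]_y+C_\e\theta^3Z_0 .
\]
\end{lemma}

\begin{proof}
Let $\ell_x(\eta)$ be the logarithm of the density, with respect to $\nu_\rho$, of the conditional law of $\eta(x)$ given the sites to its left. Then $\ell_x=0$ for $x>N$, and $\Phi=\hat m_t(\sum_{x\geq1}w_{x-1}\ell_x)$. The time derivative of $\ell_x$ has conditional mean zero, so \eqref{eq:forward} gives
\[
\frac d{dt}(\Phi-\alpha Z_0)=\hat m_t\Big(\mathbb L\Big(\sum_{x\geq1}w_{x-1}\ell_x-\alpha w_0\Big)\Big)+\vartheta j_*(\Phi-\alpha Z_0).
\]
For $x\leq0$, we have $\ell_x=-\vartheta(\eta(x)-\rho)-H(\rho|\rho^-)$. Therefore,
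\[
\sum_{x=1-r}^0w_{x-1}\ell_x=-\alpha(w_0-w_{-r})-H(\rho|\rho^-)\sum_{x=-r}^{-1}w_x .
\]
Here $w_{-r}$ is constant and $H(\rho|\rho^-)=O(\theta^2)$. For $x<0$, we have $\hat m_t(\mathbb Lw_x)=O(\theta Z_0)$. The terms with $\Gamma$ do not contribute to this, because $\hat m_t$ is exchangeable on the sites up to $0$. With $\Xi=\sum_{x>-r}w_{x-1}\ell_x$, we obtain
\begin{equation}\label{eq:Phi1}
\frac d{dt}(\Phi-\alpha Z_0)=\hat m_t(\mathbb L\Xi)+\vartheta j_*\sum_{y=-r}^{N-1}[H(p|\rho)]_y-\alpha\vartheta j_*Z_0+O(\theta^3Z_0).
\end{equation}

Consider a move $\eta\to\eta'$ in the block $\{y+1,\dots,y+r\}$. The terms of $\Xi$ with $x\leq y$ do not change. The terms inside the block add up to $w_y\Xi^\rho_{\nu^{(y)}}$. For $x>y+r$, the weight $w_{x-1}$ does not change, since the move conserves particles. Both this weight and the rate of the move are determined by the sites to the left of $x$. Given these sites, the mean of $\ell_x(\eta')-\ell_x(\eta)$ is minus a relative entropy, and hence at most zero. Thus, the first two terms on the right of \eqref{eq:Phi1} add up to at most $\sum_y[\cB+\Gamma\cB^s]_y$.

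Finally, $[\nabla\hat U]_y=[\hat U(\nu^\flat)]_{y+1}-[\hat U(\nu^\flat)]_y$. Since $\nu^{(N)}=\pi$ and $\nu^{(-r)}=\nu_{\rho^-}$,
\[
\sum_{y=-r}^{N-1}[\nabla\hat U]_y=-Z_{-r}\hat U(\nu_{\rho^-})\geq-\alpha\vartheta j_*Z_0-C_\e\theta^3Z_0 .
\]
The claim now follows from Proposition~\ref{pro:local}.
\end{proof}

The weights evolve according to the local deficit in the flux, $\mathsf s:=j_*-j(p)+\frac b2v$. Note that $|\mathsf s|\leq C(u^2+|v|)$.

\begin{lemma}\label{lem:Z}
Let $1\leq n\leq N$ and $\partial=\{-r,\dots,-1\}\cup\{n-r,\dots,n-1\}$. Then
\[
\frac d{dt}\sum_{x=0}^{n-1}Z_x=\theta\sum_{y=0}^{n-1}[\mathsf s]_y+O\Big(\sum_{y=-r}^{n-1}\big[\theta\sm+\theta^2\cN^{1/4}+\theta^3\big]_y+\theta\sum_{y\in\partial}[\cN^{1/4}]_y\Big).
\]
\end{lemma}

\begin{proof}
Only blocks which contain both $x$ and $x+1$ can change $w_x$. By \eqref{eq:forward},
\[
\frac d{dt}Z_x=\vartheta j_*Z_x+\sum_{i=1}^{r-1}\big[\pi(L_0\omega_i)+(\nu-\pi)(L_0\omega_i)+\Gamma\nu(L_0^s\omega_i)\big]_{x-i}.
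\]
The constants $\pi(L_0\omega_i)$ are $O(\theta)$, and they add up to $-\vartheta j_*+O(\theta^3)$ by Lemma~\ref{lem:W}. They thus cancel $\vartheta j_*Z_x$ up to $O(\sum_{y=x-r}^{x-1}[\theta^2|u|+\theta^3]_y)$. The last term in the bracket is $O(\theta\Gamma\sd)=O(\theta\sm)$.

The middle term is $O(\theta\cN^{1/4})$, as $\TV{\nu-\pi}\leq C\cN^{1/4}$ by Lemma~\ref{lem:block}. We use this bound when $y=x-i\in\partial$. For all other $y$, each value of $i$ occurs in the sum over $x$. By Lemmas~\ref{lem:W} and~\ref{lem:block}, these terms add up to $(\nu-\pi)(L_0W)=\theta\mathsf s+O(\theta\sn+\theta^2\cN^{1/4})$.
\end{proof}

The next lemma shows that dividing by $\bar Z$ does not destroy positivity.

\begin{lemma}\label{lem:avg}
For every $C_1>0$, there are $\e,c_1\in(0,1)$ such that for any random measure $\nu$ on a block, with expectation $\langle\cdot\rangle$,
\[
\langle\cK_\e\rangle\geq c_1\langle\cN\rangle\qquad\text{and}\qquad
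\langle\cK_\e\rangle+\langle H(p|\rho)\rangle\langle\mathsf s-C_1\sm\rangle\geq c_1\langle\cN\rangle .
\]
\end{lemma}

\begin{proof}
For small $\beta>0$, let $\mathsf x=u^2\mathbf 1_{|u|\leq\beta}$ and $\iota=\mathbf 1_{|u|>\beta}$. By Lemma~\ref{lem:G},
\[
\langle\cK\rangle\geq\frac b{12\chi}\langle\mathsf x^2+3\mathsf xv+3v^2\rangle+c_\beta\langle\iota\rangle-C\beta\langle\mathsf x^2\rangle-C\langle\iota|v|\rangle .
\]
Both $H(p|\rho)$ and $j_*-j(p)$ are bounded and non-negative. Expanding them on $\{|u|\leq\beta\}$ gives
\[
\langle H(p|\rho)\rangle\langle\mathsf s\rangle\geq\frac b{4\chi}\langle\mathsf x\rangle\langle\mathsf x+v\rangle-C\beta\langle\mathsf x^2+v^2\rangle-C\langle\iota\rangle\langle|v|\rangle .
\]
Let $\mathsf x_0=\mathsf x-\langle\mathsf x\rangle$ and $v_0=v-\langle v\rangle$. The two main terms add up to
\[
\frac b{12\chi}\Big(\langle\mathsf x_0^2+3\mathsf x_0v_0+3v_0^2\rangle+4\langle\mathsf x\rangle^2+6\langle\mathsf x\rangle\langle v\rangle+3\langle v\rangle^2\Big).
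\]
Both quadratic forms are positive definite, so this is at least $c\langle\mathsf x^2+v^2\rangle$. We fix $\beta$ so small that the errors with a factor $\beta$ are absorbed. For the other errors, we use $C|v|\leq c_\beta/4+C_\beta v^4$. We conclude that $\langle\cK\rangle$ and $\langle\cK\rangle+\langle H(p|\rho)\rangle\langle\mathsf s\rangle$ are both at least $c\langle u^4+v^2\rangle-C\langle\sn^2\rangle$. Since $\langle H(p|\rho)\rangle\langle\sm\rangle\leq C\langle u^4\rangle^{1/2}\langle\sm^2\rangle^{1/2}$, the claims follow by taking $\e$ small.
\end{proof}

\subsection{Comparison with the relative entropy}

Let $\tilde\mu_t=m_t/Z_0$ be the \textbf{tilted law}.

\begin{lemma}\label{lem:compare}
Let $\theta^2N$ be small enough.
\begin{itemize}
\item[(a)] If the initial law $\mu$ is $\lambda$-warm, with $\lambda\geq1$ and $\theta^2N\lambda\leq1$, then $\varphi_0\leq C\lambda$.
\item[(b)] If $Z_0\geq\bar Z/2$ at time $t$, then there is a probability measure $\mu'$ on $\Omega_N$ with
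\[
H(\mu'|\pi)\leq4\varphi_t\qquad\text{and}\qquad\TV{\tilde\mu_t-\mu'}\leq C\theta^2N(1+\varphi_t).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\tilde w_y=w_y/w_0$ and $M=\max_{y\leq N}|\sum_{x=1}^y(\eta(x)-\rho)|$. Then $|\log\tilde w_y|\leq\theta M+\theta^2N$. Hoeffding's maximal inequality states that $\pi(M\geq z)\leq2e^{-2z^2/N}$.

For (a), these bounds give $\mu(e^{2\theta M})\leq C$, and so $\bar Z\geq c$ at time $0$. Let $f_x$ be the density of the first $x$ coordinates of $\mu$ with respect to $\pi$, and let $\zeta=\max_{0\leq x\leq N}(-\log f_x)$. Then $\mu(\zeta>z)\leq e^{-z}$. By the chain rule, the sum of $H(p|\rho)$ over the measures $(\nu^{(y)})_{y\geq x}$ has conditional mean at most $\lambda-\log f_x$, given the first $x$ coordinates. We bound $\tilde w_y$ by its running maximum $w_y^*$ and sum by parts, with $w^*_{-1}=0$. This yields
\[
\Phi_0\leq\sum_{x=0}^{N-1}\mu\big((w_x^*-w_{x-1}^*)(\lambda-\log f_x)\big)\leq\mu\big(w_N^*(\lambda+\zeta)\big)\leq C\lambda .
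\]

For (b), let $y_*$ be the first $y$ with $\tilde w_y<\frac12$. Let $\mu'$ follow $\tilde\mu_t$ up to the site $y_*$, and continue with independent Bernoulli-$\rho$ variables. By the chain rule, $H(\mu'|\pi)\leq2\Phi/Z_0\leq4\varphi$. Moreover, $\pi(y_*<N)\leq2e^{-c/(\theta^2N)}$. The entropy inequality gives
\[
\TV{\tilde\mu_t-\mu'}\leq\mu'(y_*<N)\leq\frac{\log2+4\varphi}{-\log\pi(y_*<N)}\leq C\theta^2N(1+\varphi).\qedhere
\]
\end{proof}

\subsection{Proof of the main estimate}

\begin{proof}[Proof of Proposition~\ref{pro:main}]
We first argue up to the time at which $\theta^2N\varphi$ reaches $\frac1{16}$. By Lemma~\ref{lem:compare}(a) and continuity, this time is positive if $c_0$ is small. From \eqref{eq:CS}, we get $|Z_y/\bar Z-1|\leq\theta\sqrt{N\varphi}\leq\frac14$ for $y\geq0$, which gives the claimed bounds on $Z_y/\bar Z$. In particular, $z:=\alpha Z_0/\bar Z$ satisfies $0\leq z\leq3$ and $|z-1|\leq C\delta(1+\sqrt\varphi)$.

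Let a prime denote $\frac N\theta\frac d{dt}$, and let $\langle f\rangle=(N\bar Z)^{-1}\sum_{y=0}^{N-1}[f]_y$. Lemma~\ref{lem:Z} with $n=N$ and H\"older's inequality give
\begin{equation}\label{eq:logZ}
\big|(\log\bar Z)'-N\langle\mathsf s\rangle\big|\leq C_1N\langle\sm\rangle+C\delta(1+\sqrt X),\qquad|(\log\bar Z)'|\leq C(\sqrt X+\delta),
\end{equation}
for some constant $C_1$. We fix the corresponding $\e$ from Lemma~\ref{lem:avg}. Since $\Gamma\leq\Gamma_0\sqrt N$, Lemma~\ref{lem:Phi} applies when $c_0$ is small, and it gives
\[
(\varphi-z)'\leq-\frac N{\bar Z}\sum_{y<0}[\cK_\e]_y-N^2\langle\cK_\e\rangle-(\varphi-z)(\log\bar Z)'+C\delta .
\]
Recall that $\varphi=N\langle H(p|\rho)\rangle\leq C\sqrt X$. We insert \eqref{eq:logZ}, apply the first bound of Lemma~\ref{lem:avg} to the terms with $y<0$, and apply the second bound to the rest. The result is
\[
(\varphi-z)'\leq-c_1X+(\log\bar Z)'+C\delta(1+X).
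\]
As $\delta$ is small, an integration yields
\begin{equation}\label{eq:int}
\varphi_t+c\,\cI_t\leq C(\lambda+\delta\tau)+\log\frac{\bar Z_t}{\bar Z_0},\qquad\Big|\log\frac{\bar Z_t}{\bar Z_0}\Big|\leq C\sqrt{\tau\cI_t}+C\delta\tau,
\end{equation}
where $\bar Z_t$ is the value of $\bar Z$ at time $t$, and the second bound comes from \eqref{eq:logZ}. Young's inequality gives \eqref{eq:A}. In particular, $\theta^2N\varphi\leq Cc_0<\frac1{16}$ for small $c_0$, so the argument is valid on all of $[0,t]$.

Since $\bar Z\asymp Z_0$, and $Z_0=1$ at time $0$, the bound \eqref{eq:C} and the first half of \eqref{eq:B} follow from \eqref{eq:int}. For the second half, we repeat the argument with $\vartheta$ replaced by $2\vartheta$. This at most triples $\theta$, so it suffices to decrease $c_0$.
\end{proof}

\section{Current estimates at the triple point}\label{sec:current}

In this section, we derive the two bounds on the stationary current which are needed for Theorem~\ref{thm:main}. We write $\P_\pi$ and $\E_\pi$ for the stationary process.

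\subsection{Fluctuations up to time $N^{3/2}$}

For $t=\kappa N^{3/2}$, we set $h(t)=\kappa^{1/8}\sqrt N$. The exponent $\frac18$ is not optimal, but any positive exponent suffices for us.

\begin{proposition}\label{pro:var}
For $N^{-1/2}\leq t\leq N^{3/2}$, we have $\E_\pi[\bar J_t^2]\leq Ch(t)^2$.
\end{proposition}

We first show a weak tail bound for warm initial laws, and then improve it by the Markov property.

\begin{lemma}\label{lem:weak}
Let the initial law be $\lambda$-warm with $\lambda\geq1$. For $N^{-1/2}\leq t\leq N^{3/2}$ and $z>0$,
\[
\P\big(|\bar J_t|\geq z\lambda h(t)\big)\leq Cz^{-1/2}.
\]
\end{lemma}

\begin{proof}
We may assume that $z$ is large. Let $t=\kappa N^{3/2}$ and $\vartheta_1=(z\lambda\sqrt N)^{-1}$. Apply Proposition~\ref{pro:main} with $\vartheta\in\{\vartheta_1,2\vartheta_1\}$. Since $\tau\lambda\leq1$, we get $Z_y\asymp1$ and $\Phi\leq C\lambda$ on $[0,t]$. Moreover, $\mathcal E:=X/N$ satisfies $\theta\int_0^t\mathcal E\,ds\leq C\lambda$.

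Let $n=\lceil\sqrt\kappa N\rceil$ and $Z^{(n)}=\frac1n\sum_{x=0}^{n-1}Z_x$. By \eqref{eq:CS}, $|Z_0-Z^{(n)}|\leq C\theta\sqrt{n\lambda}$. By Lemma~\ref{lem:Z} and the inequalities of H\"older and Young,
\[
\Big|\frac d{dt}Z^{(n)}\Big|\leq C\Big(\theta\sqrt{\frac{\mathcal E}n}+\theta^2\Big(\frac{\mathcal E}n\Big)^{1/4}+\theta^3+\frac{\theta\mathcal E^{1/4}}n\Big)\leq C\Big(\theta\sqrt{\frac{\mathcal E}n}+\theta^3+\frac\theta{n^{3/2}}\Big).
\]
Integrating in time, we obtain
\[
\big|\E[e^{-\vartheta\bar J_t}]-1\big|\leq C\Big(\theta\sqrt{n\lambda}+\sqrt{\frac{\theta t\lambda}n}+\theta^3t+\frac{\theta t}{n^{3/2}}\Big)\leq C\kappa^{1/4}z^{-1/2}.
\]
Using both values of $\vartheta$ gives $\E[(e^{-\vartheta_1\bar J_t}-1)^2]\leq C\kappa^{1/4}z^{-1/2}$. On the event in the statement, $|\vartheta_1\bar J_t|\geq\kappa^{1/8}$, and so $|e^{-\vartheta_1\bar J_t}-1|\geq\frac12\kappa^{1/8}$. We conclude by Markov's inequality.
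\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:var}]
Define $\beta>0$ by $1+2\beta=2^{1/8}$, and fix $k\geq3$ with $(1+\beta)^k\geq4$. Let
\[
f(z)=\sup_{N^{-1/2}\leq t\leq N^{3/2}}\P_\pi\big(|\bar J_t|>zh(t)\big),\qquad B=\sup_{z>0}z^kf(z).
\]
The current has bounded jumps, which occur at a rate of at most $C\sqrt N$. Hence $B$ is finite for every $N$, and the times $t\leq2N^{-1/2}$ contribute at most $Cz^{-k}$ to $f(z)$.

For larger $t$, split $\bar J_t$ into its increments over the two halves of $[0,t]$, and note that $h(t)=(1+2\beta)h(t/2)$. Suppose that $|\bar J_t|>zh(t)$. Then, in absolute value, one increment exceeds $(1+\beta)zh(t/2)$, or both exceed $\beta zh(t/2)$. Let $\mathcal A$ be the event that the first one exceeds $\beta zh(t/2)$. If $\P_\pi(\mathcal A)\geq z^{-k}$, then the law of $\eta_{t/2}$ given $\mathcal A$ is $(k\log z)$-warm. The Markov property and Lemma~\ref{lem:weak} thus give for $z\geq3$ that
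\[
f(z)\leq2f((1+\beta)z)+C\sqrt{\frac{\log z}z}\,f(\beta z)+Cz^{-k}.
\]
Hence, $z^kf(z)\leq\frac34B+C$ for all $z$ above a constant $z_0$. For $z\leq z_0$, we have $z^kf(z)\leq z_0^k$. It follows that $B\leq C$, which implies the claim.
\end{proof}

\subsection{A law of large numbers}

Proposition~\ref{pro:var} and subadditivity give $\E_\pi|\bar J_t|\leq C(t/N+\sqrt N)$. We now replace the constant in front of $t/N$ by an arbitrarily small one.

\begin{proposition}\label{pro:lln}
For every $\e>0$, all $N$ large enough and all $t\geq0$,
\[
\E_\pi|\bar J_t|\leq\e\frac tN+C_\e\sqrt N .
\]
\end{proposition}

\begin{proof}
Let $T_k=2^kN^{3/2}$, and set
\[
\zeta_k=\frac N{T_k}\bar J_{T_k},\qquad\zeta_k'=\frac N{T_k}\big(\bar J_{2T_k}-\bar J_{T_k}\big).
\]
By stationarity, $\E_\pi[\zeta_k^2]-\E_\pi[\zeta_{k+1}^2]=\frac14\E_\pi[(\zeta_k-\zeta_k')^2]$. Proposition~\ref{pro:var} therefore yields
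\begin{equation}\label{eq:sum}
\sup_{k\geq0}\E_\pi[\zeta_k^2]\leq C\qquad\text{and}\qquad\sum_{k\geq0}\E_\pi[(\zeta_k-\zeta_k')^2]\leq C .
\end{equation}

Let $\e<\frac12$, and suppose that $\mathcal A_k=\{\zeta_k>\e\}$ has probability at least $\e^2$. Given $\mathcal A_k$, the law of $\eta_{T_k}$ is $\lambda$-warm with $\lambda=2\log(1/\e)$. We apply Proposition~\ref{pro:main} to this law with $t=T_k$ and $\theta=KN/T_k$, so that $\tau=K$. For fixed $K$, its assumption holds, and $\delta K\leq1$, once $k$ and $N$ are large enough in terms of $K$ and $\e$. As $\cI_t\geq0$, the bounds \eqref{eq:C} and \eqref{eq:B} give
\[
\E_\pi[e^{-\alpha K\zeta_k'}\,|\,\mathcal A_k]\geq e^{-C\lambda}\qquad\text{and}\qquad\E_\pi[e^{-2\alpha K\zeta_k'}\,|\,\mathcal A_k]\leq C_{K,\e},
\]
where $C$ does not depend on $K$. Choose $K=K(\e)$ with $e^{-K\e/4}\leq\frac12e^{-C\lambda}$. Since $\alpha\geq\frac12$, the Cauchy--Schwarz inequality shows that $\P_\pi(\zeta_k'\leq\e/2\,|\,\mathcal A_k)\geq c_\e$. Thus, $\E_\pi[(\zeta_k-\zeta_k')^2]\geq c_\e'$.

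By \eqref{eq:sum}, this can happen only for a bounded number of values of $k$. Hence, there is some $k\leq C_\e$ with $\P_\pi(\mathcal A_k)<\e^2$. As $\zeta_k$ is centered and has a bounded second moment,
\[
\E_\pi|\zeta_k|=2\E_\pi[\zeta_k^+]\leq C\e .
\]
We divide $[0,t]$ into intervals of length $T_k$ and a shorter remainder, which contributes at most $C2^k\sqrt N$. This proves the claim, after renaming $\e$.
\end{proof}

\section{Upper bound on the mixing time at the triple point}\label{sec:upper}

\subsection{From an arbitrary state to a warm law}

We first show that a fixed fraction of any warm law improves quickly.

\begin{lemma}\label{lem:step}
There are constants $c_2,C_2,\lambda_0>0$ such that the following holds. If $\mu$ is $\lambda$-warm with $\lambda\geq\lambda_0$, and $t\geq C_2N^{3/2}\lambda^{-1/2}$, then there is a measure $\mu''$ of mass $c_2$ with $\mu''\leq\mu P_t$ and $\mu''\leq e^{\lambda/8}\pi$.
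\end{lemma}

\begin{proof}
Let $\beta$ be a small constant, $K$ a large constant, and $\lambda\geq K$. We apply Proposition~\ref{pro:main} with $\theta=\beta(N\lambda)^{-1/2}$ up to the time $T=K\beta^{-1}N^{3/2}\lambda^{-1/2}$, so that $\tau=K/\lambda\leq1$. By \eqref{eq:A}, there is a time $s\leq T$ with $X_s\leq C\lambda^2/K$. By \eqref{eq:CS}, $\varphi_s\leq C\lambda/\sqrt K$.

Let $\mu'$ be given by Lemma~\ref{lem:compare}(b). Then $\TV{\tilde\mu_s-\mu'}\leq C\beta^2\leq\frac1{10}$. Since $\mu'(\log^+(\mu'/\pi))\leq H(\mu'|\pi)+1$, the set $A=\{\mu'\leq e^{\lambda/8}\pi\}$ satisfies $\mu'(A)\geq\frac9{10}$ for $K$ large.

By \eqref{eq:B}, the variable $\mathsf w=e^{-\vartheta\bar J_s}/\E[e^{-\vartheta\bar J_s}]$ satisfies $\E[\mathsf w^2]\leq C_K$. The measure
\[
\eta\mapsto\E\big[\mathsf w\,\mathbf 1_{\mathsf w\leq10C_K}\mathbf 1_{\eta_s=\eta}\big]
\]
thus has mass at least $\frac9{10}$, and it is bounded by $\tilde\mu_s$ and by $10C_K\,\mu P_s$. Its minimum with $\mathbf 1_A\mu'$ has mass at least $\frac7{10}$. Dividing this minimum by $10C_K$ proves the claim at time $s$. We apply $P_{t-s}$ to obtain it for all $t\geq T$.
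\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Let $\lambda\geq\lambda_0$, and let $\mu\leq e^\lambda\pi$ be a measure of mass at most $1$. If its mass is at least $e^{-\lambda}$, then its normalization is $2\lambda$-warm. By Lemma~\ref{lem:step}, after a time $C_2N^{3/2}\lambda^{-1/2}$ we can split off a fraction $c_2$ of the mass, which is bounded by $e^{\lambda/4}\pi$. The remainder is still bounded by $e^\lambda\pi$, so we can repeat this step. After $n$ rounds, the parts which were split off add up to at most $ne^{\lambda/4}\pi$. The remainder has mass at most $\max(e^{-c_2n},e^{-\lambda})$.

Now let $\lambda_k=2^k\lambda$ and $n_k=\lceil c_2^{-1}(k+\log\frac1\e)\rceil$ for $k\geq1$. If $\lambda$ is large enough in terms of $\e$, then $n_k\leq e^{\lambda_k/4}$ and $e^{-\lambda_k}\leq\e e^{-k}$ for all $k$. Hence, $n_k$ rounds turn a measure bounded by $e^{\lambda_k}\pi$ into one bounded by $e^{\lambda_{k-1}}\pi$, up to a loss of mass of at most $\e e^{-k}$.

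A point mass is $\lambda_k$-warm for some finite $k$. Descending from there to $\lambda$, we lose a mass of at most $\e$, and we need a time of at most
\[
\sum_{k\geq1}n_kC_2N^{3/2}\lambda_k^{-1/2}\leq C_\e N^{3/2}\lambda^{-1/2}.
\]
It remains to choose $\lambda$ as a large multiple of $1+N^3/t^2$.
\end{proof}

\subsection{From a warm law to equilibrium}

\begin{proposition}\label{pro:warm}
For all $\lambda\geq1$ and $\e>0$, there is a constant $M$ such that for all $N$ large enough, every $\lambda$-warm law $\mu$ satisfies $\TV{\mu P_{MN^{3/2}}-\pi}\leq\e$.
\end{proposition}

\begin{proof}
Fix $K\geq1$, and let $T=MN^{3/2}$ and $\theta=K/(M\sqrt N)$, so that $\tau=K$. We write $o(1)$ for terms which vanish, uniformly in $\mu$ and $s\in[0,T]$, when first $N\to\infty$ and then $M\to\infty$. In particular, $\theta^2N$ and $\delta$ are $o(1)$, and Proposition~\ref{pro:main} applies.

By Proposition~\ref{pro:lln}, for any $\e'>0$ and $s\leq T$,
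\[
\E|\vartheta\bar J_s|\leq e^\lambda\E_\pi|\vartheta\bar J_s|\leq2e^\lambda K(\e'+C_{\e'}/M).
\]
Thus $\E|\vartheta\bar J_s|=o(1)$. By \eqref{eq:B}, the second moment of $e^{-\vartheta\bar J_s}$ is at most $C_{K,\lambda}$, so $\E|e^{-\vartheta\bar J_s}-1|=o(1)$. This has two consequences. First, $\TV{\tilde\mu_s-\mu P_s}=o(1)$. Second, \eqref{eq:C} gives $\cI_T\leq C\lambda+o(1)$, with $C$ independent of $K$.

By \eqref{eq:CS}, there is then a time $s\leq T$ with $\varphi_s\leq C\sqrt{\lambda/K}+o(1)$. Lemma~\ref{lem:compare}(b) and Pinsker's inequality yield
\[
\TV{\mu P_T-\pi}\leq\TV{\mu P_s-\pi}\leq C(\lambda/K)^{1/4}+o(1).
\]
We choose first $K$ and then $M$ large.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:main}]
By Theorem~\ref{thm:density}, for every initial state, the law at time $N^{3/2}$ is within distance $\e/3$ of a $\lambda$-warm law, where $\lambda$ depends only on $\e$. Proposition~\ref{pro:warm} for $\e/3$ then gives $t^N_{\mathrm{mix}}(\e)\leq C_\e N^{3/2}$.

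Next, let $t=\kappa N^{3/2}$ for a fixed $\kappa>0$, and apply Theorem~\ref{thm:density} with error $\frac12$. For $\lambda=C(1+\kappa^{-2})$, we get
\[
1-\TV{P_t(\eta,\cdot)-\pi}\geq e^{-\lambda}\sum_{\eta'}\min\big(P_t(\eta,\eta'),e^\lambda\pi(\eta')\big)\geq\tfrac12e^{-\lambda}.
\]
Hence, $t^N_{\mathrm{mix}}(\e)\leq\kappa N^{3/2}$ whenever $\e>1-\frac12e^{-\lambda}$.
\end{proof}

\section{Lower bound on the mixing time}\label{sec:lower}

We show that the number of particles is almost conserved on time scales below $N^{3/2}$.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Let $J_t'$ be the net number of particles which have left at the right boundary until time $t$. Reflecting the segment and exchanging particles with holes gives a lattice gas which satisfies (A1)--(A3) with flux $p\mapsto j(1-p)$, and whose current is $J_t'$. Hence, Proposition~\ref{pro:var} also applies to $J_t'-j_*t$. Since $|\eta_t|-|\eta_0|=J_t-J_t'$, we get for $t=\kappa N^{3/2}$ with fixed $\kappa\in(0,1]$ that
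\[
\E_\pi\big[(|\eta_t|-|\eta_0|)^2\big]\leq C\kappa^{1/4}N .
\]
By Chebyshev's inequality, there is a state $\eta$ such that the set
\[
A=\big\{\eta'\in\Omega_N\colon\big||\eta'|-|\eta|\big|\leq\kappa^{1/16}\sqrt N\big\}
\]
satisfies $P_t(\eta,A)\geq1-C\kappa^{1/8}$. Under $\pi$, the number of particles is binomial, so $\pi(A)\leq C(\kappa^{1/16}+N^{-1/2})$. For every $\e\in(0,1)$, we can thus choose $\kappa>0$ such that $t^N_{\mathrm{mix}}(\e)\geq\kappa N^{3/2}$ for all $N$ large enough.

Together with the last bound of Section~\ref{sec:upper}, this shows that $t^N_{\mathrm{mix}}(\e)/t^N_{\mathrm{mix}}(\frac12)$ stays bounded away from $1$ when $\e$ is close to $1$. Hence there is no cutoff.
\end{proof}

\end{document}
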